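\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Partial transport at the common region]{Sharp free boundary regularity at the common region in the optimal partial transport problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For overlapping densities, the free boundary in optimal partial transport is known to be regular away from the common region, but only $C^{0,1/2}$ near it. We determine its regularity at points of contact with the common region, for convex domains in every dimension. If the target has a $C^1$ boundary, the free boundary is Lipschitz near such points for densities bounded away from zero and infinity, and $C^1$ for continuous densities. If the target is $C^{1,\alpha}$ and the densities are H\"older continuous, the partial transport is bi-Lipschitz there. If moreover the densities are Lipschitz and differ at the contact point, the normal has modulus of continuity $1/|\log r|$. This modulus is attained for two balls with constant densities, so $C^{1,\alpha}$ regularity fails in general. We also give conditions which force or exclude contact, answering a question of Indrei.
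\end{abstract}

\maketitle

\section{Introduction}

Let $f,g\in L^1(\R^n)$, $n\geq2$, be non-negative, and let $0<m\le\min\{\|f\|_{L^1},\|g\|_{L^1}\}$. In optimal partial transport one minimizes
\begin{equation}\label{cost}
\int_{\R^n\times\R^n}|x-y|^2\,d\gamma(x,y)
\end{equation}
among the non-negative measures $\gamma$ of mass $m$ whose marginals $f_m$ and $g_m$ satisfy $f_m\le f$ and $g_m\le g$. Suppose that $f$ and $g$ are bounded away from zero and infinity on bounded convex domains $\Omega$ and $\Lambda$, and vanish elsewhere. The support of $f_m$ is the active region, and
$$\Gamma:=\Omega\cap\p(\spt f_m)$$
is the free boundary. Everything said below about $\Gamma$ applies to the free boundary in $\Lambda$ after exchanging $f$ and $g$.

Caffarelli and McCann \cite{CM} related (\ref{cost}) to a double obstacle problem for the Monge-Amp\`ere equation, and proved that $\Gamma$ is $C^{1,\alpha}_{loc}$ when the domains are strictly convex and separated by a hyperplane. Figalli \cite{F1} allowed the domains to overlap. He showed that for $m\geq m_0:=\|\min\{f,g\}\|_{L^1}$ the minimizer is unique and is induced by a map $T$, and that the common region $\Omega\cap\Lambda$ is active. For strictly convex domains he proved that $\Gamma$ is $C^1$ away from the common region. Indrei \cite{I1} raised this to $C^{1,\alpha}_{loc}$; see also \cite{CI,CL}. For uniformly convex $C^2$ domains and H\"older densities, Chen, Liu and X.-J. Wang \cite{CLW} obtained $C^{2,\alpha}$ regularity in the separated case, and noted that it persists for overlapping domains away from the closure of the common region. Regularity up to $\p\Omega$ is studied in \cite{CLW2}.

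All of these results stop short of the \emph{contact set} $\Gamma\cap\p\Lambda$, where the free boundary meets the common region. The reason is that they rest on two facts: the normal to $\Gamma$ at $x$ points along $T(x)-x$, and the active region has an interior ball of radius $|T(x)-x|$ at $x$. At a contact point $T(x)=x$, and both facts become empty. To our knowledge, the best result which includes these points is Figalli's global $C^{0,1/2}$ estimate \cite{F2}. Indrei \cite[\S5, Problem 1]{I1} asked whether contact can happen, pointing out that otherwise the whole of $\Gamma$ would be $C^{1,\alpha}_{loc}$.

Our first aim is a regularity theory at the contact set. Let $m>m_0$, and let $x_0$ be a contact point. We prove the following statements in a neighborhood of $x_0$.
\begin{enumerate}
\item If $\p\Lambda$ is $C^1$, then $\Gamma$ is a Lipschitz graph (Theorem \ref{lip}).
\item If also $f,g$ are continuous, then $\Gamma$ is a $C^1$ hypersurface, tangent to $\p\Lambda$ at $x_0$, and $f(x_0)\geq g(x_0)$ (Theorem \ref{cone}).
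\item If $\p\Lambda$ is $C^{1,\alpha}$ and $f,g$ are $C^{0,\alpha}$, then $T$ is bi-Lipschitz up to $\Gamma$ (Theorem \ref{bilip}).
\item If also $f,g$ are Lipschitz and $f(x_0)\ne g(x_0)$, then the unit normal $N$ of $\Gamma$ satisfies (Theorem \ref{logthm})
$$|N(x)-N(\tilde x)|\le\frac{C}{\big|\log|x-\tilde x|\big|}.$$
\end{enumerate}
For strictly convex domains, (1), (2) and (4) combine with \cite{I1} into statements about the entire free boundary (Corollary \ref{global}).

Our second aim is to show that contact does happen and that (4) cannot be improved. There is no contact if $\p\Lambda$ is $C^1$ and the densities are restrictions of Lipschitz functions $f\le g$ on $\R^n$ (Theorem \ref{nocontact}). On the other hand, if $\sup g<\inf f$ and $m$ is close to $m_0$, then $\Gamma$ contains whole pieces of $\p\Lambda$ (Theorem \ref{contact}). For two overlapping unit balls with densities $2$ and $1$, the free boundary leaves $\p\Lambda$ at the exact rate $s/|\log s|$ (Theorem \ref{sharp}). Thus even for analytic, uniformly convex data, $\Gamma$ need not be $C^{1,\alpha}$ for any $\alpha>0$.

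Near a contact point the dual potential solves an obstacle problem whose right-hand side vanishes outside $\Lambda$. No uniform ellipticity is available a priori. The central step is a Liouville theorem (Theorem \ref{liouville}), which says that every blow-up is one-dimensional. We prove it without any boundary regularity, by comparing a solution with its images under affine maps which preserve a half-space or push it into itself. Once (3) is known, the derivatives of the potential solve a uniformly elliptic equation with a Robin condition that degenerates on the contact set. The logarithm arises because a slope $\e$ improves by $c\e^2$ from one scale to the next.

Several ingredients have predecessors. The obstacle formulation comes from \cite{CM,F1}, and auxiliary functions generated by affine invariance appear in the obliqueness estimates of \cite{C4,CLW}. For the classical obstacle problem with zero Dirichlet data, tangential contact with the fixed boundary is due to Shahgholian and Uraltseva \cite{SU}, and $C^{1,\mathrm{Dini}}$ regularity is known to fail there; see \cite{PSU}. Lemma \ref{extend} adapts a blow-up device of Indrei and Minne \cite{IM,I2}, and Lemma \ref{pos} adapts a barrier of Caffarelli \cite{C5}.

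In \S\ref{S2} we derive the obstacle problem and list the tools we need. Statements (1)--(3) are proved in \S\ref{S3}, and (4) in \S\ref{S4}. The criteria for contact and the example are in \S\ref{S5}. Some remaining questions are collected in \S\ref{S6}, and a perturbation lemma is proved in the appendix.

\section{Preliminaries}\label{S2}

\subsection{Notation}
We write $y=(y',y_n)$, $\nabla'$ for the gradient in $y'$, $H:=\{y_n>0\}$, $q(y):=|y|^2/2$, and $d_E:=\operatorname{dist}(\cdot,E)$. The inner unit normal of $\Lambda$ is $\nu$. The Monge-Amp\`ere measure $M_v(E):=|\p v(E)|$ of a convex function is identified with its density when it has one. Regularity assumptions on $f$ and $g$ refer to their restrictions to $\ov\Omega$ and $\ov\Lambda$. The positive constants $c,C$ may depend on the data and on the contact point under study.

\subsection{Setup}
The following holds throughout the paper.

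\medskip
\noindent\textbf{Assumption 1:} $\Omega$ and $\Lambda$ are bounded, open and convex. The densities $f$ and $g$ lie between two positive constants on $\Omega$ and $\Lambda$, respectively, and vanish outside their closures. Moreover $m_0<m\le\min\{\|f\|_{L^1},\|g\|_{L^1}\}$.
\medskip

Let $\gamma$ minimize (\ref{cost}). As in \cite[\S2]{CM}, add to $\ov\Omega$ an isolated point of mass $\|g\|_{L^1}-m$ and to $\ov\Lambda$ one of mass $\|f\|_{L^1}-m$, and extend the cost $q(x-y)$ by zero. Since the minimum of (\ref{cost}) is nondecreasing in $m$, the natural extension of $\gamma$ is optimal for this balanced problem. Kantorovich duality therefore gives a constant $\lambda$ and continuous functions $\varphi\geq0$ on $\ov\Omega$ and $\psi\le\lambda$ on $\ov\Lambda$ such that
\begin{equation}\label{dual}
\begin{gathered}
\psi(y)-\varphi(x)\le q(x-y),\quad\text{with equality on }\spt\gamma,\\
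\varphi=0\ \text{ a.e. on }\{f_m<f\},\qquad\psi=\lambda\ \text{ a.e. on }\{g_m<g\}.
\end{gathered}
\end{equation}
As $m>m_0$, the plan $\gamma$ is not concentrated on the diagonal, so $\lambda>0$. On $\R^n$ define
$$w(x):=\max\Big\{0,\max_{y\in\ov\Lambda}\big(\psi(y)-q(x-y)\big)\Big\},\qquad z(y):=\min_{x\in\ov\Omega}\big(w(x)+q(x-y)\big).$$
Then $0\le w\le\varphi$ on $\ov\Omega$, so (\ref{dual}) holds with $w$ in place of $\varphi$. Also $z\geq\psi$ on $\ov\Lambda$ with equality on $\spt g_m$, whence $\psi=\min\{z,\lambda\}$. On $\ov\Omega$ we have $z\le w\le\lambda$.

The function $u:=q+w$ is convex, and $v:=q-z$ is the Legendre transform of its restriction to $\ov\Omega$. Thus $x\in\p v(y)$ if and only if $x$ attains the minimum defining $z(y)$. For $x\in\Omega$ this is equivalent to $y\in\p u(x)$. Set
$$K:=\{z=0\}=\ov\Omega\cap\{w=0\},\qquad U:=\Lambda\cup\{z>0\},\qquad h:=\frac{g}{f(\nabla v)}.$$
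The definitions give
\begin{equation}\label{basic}
q(y-x)\le z(y)\le\tfrac12d_K(y)^2\qquad\text{for }x\in\p v(y).
\end{equation}
In particular $\sqrt{2z}$ is $1$-Lipschitz, and $\p v(y)=\{y\}$ for $y\in K$. For $x\in K$, the function
$$v_x:=q(\cdot-x)-z$$
differs from $v$ by an affine function, and $0\le v_x\le q(\cdot-x)$.

\begin{dfn}
A ray is a segment $[x,y]$ with foot $x\in(K\cap\Omega)\setminus\ov\Lambda$ and end $y\in\p\Lambda$ such that $x\in\p v(y)$. The last condition means that $v_x=0$ on $[x,y]$.
\end{dfn}

\begin{lem}\label{structure}
(a) $M_v$ is absolutely continuous, equal to $1$ on $K$ and to $g_m/f(\nabla v)$ off $K$. In $\{z<\lambda\}$ we have $M_v\geq h\chi_\Lambda$, with equality off $K$. Moreover $f_m,g_m\geq\min\{f,g\}$.

(b) If $x\in\Omega$, every point of $\p u(x)\setminus(\ov\Lambda\cup\{x\})$ lies on a ray with foot $x$.

(c) $\Omega\cap\spt f_m=\Omega\cap\p v(\ov\Lambda)=\Omega\cap\ov U$. In particular $\Gamma\subset K\setminus\Lambda$.
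\end{lem}

\begin{proof}
(a) As in \cite{F1}, consider $\gamma+(Id\times Id)_\#(f-f_m)$. This plan is concentrated on $\{x\in\p v(y)\}$, and its marginals are $f$ and $g_m+f-f_m$. Since $\p v(\R^n)\subset\ov\Omega$ and almost every $x$ is a subgradient at no more than one point,
$$M_v=\frac{g_m+f-f_m}{f(\nabla v)}.$$
Off $K$ we have $f_m=f$, and in $\{z<\lambda\}$ we have $g_m=g$. On $K$ the map $\p v$ is the identity, so $M_v=1$ and $f\geq f_m=g_m=g$ a.e. there. This proves everything except $g_m\geq\min\{f,g\}$, which follows by exchanging $f$ and $g$.

(b) We have $u=\max\{q,\tilde u\}$, where $\tilde u$ is convex with subgradients in $\ov\Lambda$. Hence such a point exists only if $w(x)=0$, and then it lies between $x$ and a point of $\p u(x)\cap\ov\Lambda$. By convexity $x\notin\ov\Lambda$. Stop the segment when it first meets $\ov\Lambda$.

(c) By the proof of (a), $f_m>0$ a.e. in $\Omega\cap U$, and clearly $\spt f_m\subset\p v(\ov\Lambda)$. If $x\in\Omega\setminus\ov U$, then $u=q$ near $x$, so $\p u(x)=\{x\}$ and $x\notin\p v(\ov\Lambda)$.
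\end{proof}

\subsection{Tools}
We use the linear elliptic theory of \cite{GT} freely. The next lemma contains the comparison principle and two standard consequences; see \cite{F3}. For (c), add to either function the convex function with zero boundary values and Monge-Amp\`ere measure $|M_v-M_{\tilde v}|$, and use Alexandrov's estimate.

\begin{lem}\label{comp}
Let $O\subset\R^n$ be bounded and open.

(a) If $v,\tilde v$ are convex on $\R^n$ and $M_v\le M_{\tilde v}$ in $O$, then $\min_{\ov O}(v-\tilde v)=\min_{\p O}(v-\tilde v)$.

(b) If $O$ and $v$ are convex, and $0\le v\le t$ and $M_v\geq\sigma>0$ in $O$, then $|O|\le C(n,\sigma)t^{n/2}$.

(c) If $O$ is convex and the convex functions $v,\tilde v\in C(\ov O)$ agree on $\p O$, then $|v-\tilde v|\le C(n)\diam(O)\,\big(|M_v-M_{\tilde v}|(O)\big)^{1/n}$.
\end{lem}

\begin{thm}[Caffarelli \cite{C1,C2,C3}]\label{caff}
Let $v$ be convex with $0<\sigma\le M_v\le1/\sigma$ in an open set $O$. If the set where $v$ equals a supporting affine function is not a point, it has no extreme point in $O$. If $v$ is strictly convex in $O$, then $v\in C^{1,\beta}_{loc}(O)$ with $\beta=\beta(n,\sigma)$, and $v\in C^{2,\alpha}_{loc}(O)$ when $M_v\in C^{0,\alpha}$, $0<\alpha<1$. The estimates are uniform for uniformly bounded functions with uniformly bounded data whose sections of a fixed height are compactly contained in $O$.
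\end{thm}

If the graph of $v$ contains no line, the centered section $\Sigma_t(p)$ is the set $\{y:v(y)<v(p)+b\cdot(y-p)+t\}$, with $b$ chosen so that its barycenter is $p$ \cite[Theorem A.7]{CM}. We write $\frac12\cdot\Sigma$ for the dilation about the barycenter. The following is a case of \cite[Lemma 7.6]{CM}.

\begin{lem}\label{decay}
Let $p\in X:=\spt M_v$, and let $X\cap\Sigma_t(p)$ be convex. Suppose that $M_v(\Sigma_{st}(y))\le C M_v(\frac12\cdot\Sigma_{st}(y))$ for all $y\in X\cap\Sigma_t(p)$ and $s\le1$. Then $\Sigma_{st}(p)\subset\frac12\cdot\Sigma_t(p)$ for all $s\le s_0(n,C)$.
\end{lem}

\section{The $C^1$ regularity theory}\label{S3}

In this section $\p\Lambda$ is $C^1$, $0\in K\cap\p\Lambda$, and $\nu(0)=e_n$. Since $z\le q$, we have $z<\lambda$ near $0$. We begin with a growth estimate which replaces the separation of the domains.

\begin{lem}\label{growth}
For $x\in K$ and $y\in\ov\Lambda$ close to $0$,
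$$|y-x|\le C\big(d_\Lambda(x)+v_x(y)^{1/2}\big).$$
\end{lem}

\begin{proof}
Take a small $s>d_\Lambda(x)+v_x(y)^{1/2}$. By convexity, $\Lambda\cap B_{2s}(x)$ contains a ball of radius $cs$. The convex hull $E$ of this ball and $y$ lies in $\ov\Lambda\cap\{z<\lambda\}$, and $0\le v_x\le2s^2$ on $E$. By Lemmas \ref{structure}(a) and \ref{comp}(b),
$cs^{n-1}(|y-x|-2s)\le|E|\le Cs^n$.
\end{proof}

From now on we also assume $0\in\Omega$. By Lemma \ref{structure}(c), this covers every contact point.

\begin{lem}\label{rays}
Every point outside $\Lambda\cup K$ and close to $0$ lies on a ray. The rays which meet $B_s$ shrink to $\{0\}$ as $s\to0$, and for small $s$ each such ray $[x,y]$ satisfies
\begin{equation}\label{oblique}
|y-x|\le C_0\,d_\Lambda(x),\qquad|y-x|\le C_0(y_n-x_n).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{structure}(b), the convex set $\p u(0)=\{v_0=0\}$ lies in $\ov\Lambda$. Lemma \ref{growth} then gives $\p u(0)=\{0\}$, so $\p u(x)$ shrinks to $\{0\}$ as $x\to0$. By (\ref{basic}), $\p v(B_s)\subset B_{2s}$. Hence the rays meeting $B_s$ shrink to $\{0\}$, and Lemma \ref{growth} gives the first inequality. Since $\p\Lambda$ is $C^1$, we have $d_\Lambda(x)\le y_n-x_n+o(1)|y-x|$, and the second follows after enlarging $C_0$.

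A point $y\notin\ov\Lambda\cup K$ close to $0$ lies on a ray by Lemma \ref{structure}(b). If $y\in\p\Lambda\setminus K$, approximation by such points gives $x\in K\cap\p v(y)$. Here $x\ne y$ and $v_x(y)=0$, so $x\notin\ov\Lambda$ by Lemma \ref{growth}.
\end{proof}

\begin{thm}[Lipschitz regularity]\label{lip}
Let $\p\Lambda$ be $C^1$. Then $\Gamma\cap\p\Lambda=K\cap\Omega\cap\p\Lambda$, and $\Gamma$ is a Lipschitz graph near each point of this set.
\end{thm}

\begin{proof}
At a point $y$ of a ray with foot $x$ we have $\nabla z(y)=y-x$ whenever the gradient exists. So $|\nabla z|\le C_0\p_nz$ a.e. outside $\ov\Lambda$ near $0$, and $z$ is nondecreasing there in all directions $\xi$ close to $e_n$. These directions also point into $\Lambda$. Thus, in a small ball about $0$, $y\in U$ implies $y+t\xi\in U$ for $t>0$. As $U$ is open and $0\in\p U$, it is locally the region above a Lipschitz graph through $0$. This graph is $\Gamma$, by Lemma \ref{structure}(c).
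\end{proof}

To go further we classify the blow-ups of $z$. Fix $h_0>0$ and the constant $C_0$ of (\ref{oblique}).

\begin{dfn}\label{gs}
A global solution is a function $Z:\R^n\to[0,\infty)$ such that $V:=q-Z$ is convex and the following hold.

(i) $M_V\geq h_0\chi_H$, with equality in $\{Z>0\}$.

(ii) Every point of $\{Z>0\}\setminus\ov H$ lies on a ray of $Z$. By this we mean a segment $[x,y]$ with $x_n<0=y_n$ and $|y-x|\le C_0|x_n|$ on which $Z=q(\cdot-x)$.
\end{dfn}

If $x\in\p V(y)$, convexity gives $0\le Z(x)\le Z(y)-q(y-x)$. So, as before, $\sqrt{2Z}$ is $1$-Lipschitz, $\nabla Z=0$ and $M_V=1$ on $\{Z=0\}$, and $V_x:=q(\cdot-x)-Z\geq0$ whenever $Z(x)=0$. Such points $x$ exist by (ii).

The class of global solutions is invariant under the rigid motions preserving $H$ and under $Z\mapsto R^{-2}Z(R\,\cdot)$. Any sequence in it with $Z(0)$ bounded has a subsequence converging locally uniformly to a global solution. Indeed, Monge-Amp\`ere measures converge weakly, and the rays through a fixed point stay bounded.

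\begin{lem}\label{gsreg}
For a global solution, $V\geq c|y|^2-C$ on $\R^n$. Moreover $V$ is strictly convex and $C^1$ in $H$, and smooth in $H\cap\{Z>0\}$.
\end{lem}

\begin{proof}
The proof of Lemma \ref{growth} gives the lower bound on $\ov H$. By (ii), $Z(y)\le Z(y',0)$ for $y_n<0$, so the bound holds everywhere. Hence the set where $V$ equals a supporting affine function is compact. If it is not a point, its extreme points lie outside $H$ by Theorem \ref{caff}, and so does the whole set. The rest follows from Theorem \ref{caff} and Schauder theory.
\end{proof}

In particular, the derivatives of $Z$ and all affine functions solve the elliptic equation $V^{ij}\p_{ij}F=0$ in $H\cap\{Z>0\}$, where $(V^{ij})=(D^2V)^{-1}$. For $\xi\in\R^n$, let
$$\zeta(y):=\min_{x\in\p V(y)}\xi\cdot(y-x)$$
be the one-sided derivative of $Z$ in the direction $\xi$. The next lemma is a maximum principle for $\zeta$ which holds across $\p H$.

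\begin{lem}\label{linear}
Let $Z$ be a global solution, $\xi_n\geq0$, $A\geq0$, and $\ell$ affine. Let $O\subset\{Z>0\}$ be bounded and open, and let $P\geq\frac n2|x|$ for all $x\in\p V(\ov O)$. Then
$$\zeta+A(V-P|y_n|)+\ell\geq0\ \text{ on }\p O\quad\Longrightarrow\quad\zeta+A(V+P|y_n|)+\ell\geq0\ \text{ in }O.$$
The same holds after adding an affine function to $V$ in both inequalities.
\end{lem}

\begin{proof}
For small $t>0$ put
$$y^t:=\big(y',(1-At)^{-n/2}y_n\big)+t\xi,\qquad V^t(y):=(1-At)V(y^t)-t\,\xi\cdot y-t\ell(y).$$
The map $y\mapsto y^t$ sends $H$ into $H$ and has determinant $(1-At)^{-n/2}$. Hence $M_{V^t}\geq h_0\chi_H=M_V$ in $O$. By Lemma \ref{comp}(a), the function
$$\frac{V-V^t}{t}(y)=AV(y^t)+\xi\cdot y+\ell(y)-\frac{V(y^t)-V(y)}t$$
attains its minimum over $\ov O$ on $\p O$. Now $y^t-y=t(\xi+\frac n2Ay_ne_n)+O(t^2)$, and
$$x\cdot(y^t-y)\le V(y^t)-V(y)\le x^t\cdot(y^t-y)\qquad\text{for }x\in\p V(y),\ x^t\in\p V(y^t).$$
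Let $t\to0$. By the right inequality and the closedness of the graph of $\p V$, the lower limit of the minimum over $\p O$ is non-negative. By the left inequality, the upper limit at $y\in O$ is at most $\zeta+A(V+P|y_n|)+\ell$. The last assertion amounts to changing $\ell$.
\end{proof}

\begin{lem}\label{extend}
Let $Z$ be a global solution and $\xi_n\geq0$. If $\zeta\geq0$ in $\{y_n<0\}$, then $\zeta\geq0$ in $\R^n$.
\end{lem}

\begin{proof}
Fix a zero $x$ of $Z$ and let $S_R:=\{V_x<R^2\}$. For large $R$, Lemma \ref{gsreg} gives $S_R\subset B_{CR}$. So there is $C_1$, independent of $R$, such that $|\zeta|\le C_1R$ on $\ov{S_R}$ and $P=C_1R$ is admissible in Lemma \ref{linear}.

For $\eta>0$, apply that lemma to $V_x$ with
$$O=S_R\cap\{Z>0\}\cap\{y_n>-\eta\},\qquad A=C_1/R,\qquad\ell=C_1^2(y_n+2\eta).$$
Its hypothesis holds because $\ell\geq AP|y_n|$ and $\zeta+C_1V_x/R\geq0$ on $\p O$. Letting $R\to\infty$ and $\eta\to0$, we get $\zeta\geq-2C_1^2y_n$ in $\ov H$. Let $M\geq0$ be the least constant with $\zeta+My_n\geq0$ in $\ov H$, and suppose $M>0$.

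We claim that for some $c>0$ and all large $R$,
\begin{equation}\label{gap}
\zeta+My_n\geq cR\qquad\text{on }\ov{S_R}\cap\{3C_1y_n\geq R\}.
\end{equation}
Otherwise a sequence of rescalings $R^{-2}Z(R\,\cdot)$ converges to a global solution $\tilde Z$ for which $\p_\xi\tilde Z+My_n$ is non-negative in $H$ and vanishes at a point of $H$. Here we use that gradients of convex functions converge locally uniformly where the limit is $C^1$. The zero set is closed in $H$ and lies in $\{\tilde Z>0\}$, so it is open by the strong maximum principle. Thus $\p_\xi\tilde Z=-My_n$ in $H$, and $\tilde Z(e_n+t\xi)\to-\infty$ as $t\to\infty$. This contradiction proves (\ref{gap}).

Now let $O=S_R\cap\{Z>0\}\cap H$. For a small $\tau>0$ independent of $R$,
$$\zeta+My_n+\tau(V_x/R-3C_1y_n)\geq0\qquad\text{on }\p O.$$
This is clear on $\p H$. It holds on $\{Z=0\}$ if $3C_1\tau\le M$, and on $\p S_R$ by (\ref{gap}). Lemma \ref{linear} with $A=\tau/R$ and $\ell=(M-2\tau C_1)y_n$ yields $\zeta+My_n+\tau(V_x/R-C_1y_n)\geq0$ in $O$. Letting $R\to\infty$, we find that $M-\tau C_1$ is admissible in place of $M$, a contradiction.
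\end{proof}

\begin{thm}[Global solutions are one-dimensional]\label{liouville}
If $Z$ is a global solution, then $h_0\le1$ and $Z$ is a nondecreasing function of $y_n$ alone. If $0\in\ov{\{Z>0\}}$, then
$$Z=Z^b:=\tfrac12(y_n+b)_+^2-\tfrac{h_0}2(y_n)_+^2,\qquad b=\sqrt{2Z(0)}.$$
\end{thm}

\begin{proof}
Let $\theta$ be the supremum of $|y'-x'|/|x_n|$ over all rays $[x,y]$ of all global solutions, with $\theta=0$ if there are none. Every global solution satisfies $|\nabla'Z|\le\theta\,\p_nZ$ a.e. in $\{y_n<0\}$. We show that $\theta=0$.

Suppose $\theta>0$. By invariance and compactness, some global solution $Z$ has a ray from $x=-e_n$ to $\bar y=\theta e_1$. Take $\xi=\theta e_n-e_1$. Then $\zeta\geq0$ in $\{y_n<0\}$, hence everywhere by Lemma \ref{extend}. Since $x\in\p V(\bar y)$ and $\xi\cdot(\bar y-x)=0$, we have $\zeta(\bar y)=0$.

The set $S:=\{V_x<1/8\}$ is bounded and convex, and contains $\bar y$. On $\{Z=0\}$ we have $V_x=q(\cdot-x)$, so
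\begin{equation}\label{below}
\ov S\cap\{Z=0\}\subset\{y_n\le-1/2\}.
\end{equation}
By the strong maximum principle, either $\zeta\equiv0$ or $\zeta>0$ on $\ov S\cap H$.

Suppose $\zeta\equiv0$ there, and let $p=\bar y+s\xi\in H$ with $s>0$ small. For $y\in\p H$ near $\bar y$ we have $Z(y+s\xi)=Z(y)\le q(y-x)$, with equality at $\bar y$. Hence $\nabla'Z(p)=(\bar y-x)'$. Together with $\xi\cdot\nabla Z(p)=0$, this gives $\nabla Z(p)=\bar y-x$. So the non-negative function $Z-\frac12|\nabla Z|^2$ vanishes at $p$. But its gradient at $p$ is $D^2V\,\nabla Z\ne0$, a contradiction.

Thus $\zeta>0$ on $\ov S\cap H$. Let $O=S\cap\{Z>0\}$, take $P\geq1$ as in Lemma \ref{linear}, and consider
$$\Phi:=V_x-\tfrac1{16}-P|y_n|-2Py_n.$$
By (\ref{below}), $\Phi\geq0$ on $\p O\cap\{y_n\le1/(48P)\}$. The rest of $\p O$ lies in a compact subset of $\ov S\cap H$. Hence $\zeta+A\Phi\geq0$ on $\p O$ for a small $A>0$. Lemma \ref{linear} gives $\zeta(\bar y)\geq A/16$, again a contradiction.

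So $\theta=0$. Lemma \ref{extend}, applied with $\xi=\pm e_i$ for $i<n$ and with $\xi=e_n$, shows that every global solution is a nondecreasing function of $y_n$. Then $M_V=1-Z''$, so $Z''=(1-h_0\chi_H)\chi_{\{Z>0\}}$ in the sense of distributions. If $Z\equiv0$, then $h_0\le M_V=1$. Otherwise $Z''=1-h_0$ for large $y_n$, and $Z\geq0$ forces $h_0\le1$. Integration gives the formula.
\end{proof}

For the rest of the section $f$ and $g$ are continuous, and $h_0:=g(0)/f(0)$.

\begin{cor}\label{blowup}
Let $y_k\in\p\Lambda$, $y_k\to0$, $r_k\to0$, and $z(y_k)\le Cr_k^2$. Then a subsequence of $r_k^{-2}z(y_k+r_k\,\cdot)$ converges locally uniformly to a global solution. In particular $h_0\le1$. If $[x_k,y_k]$ are rays of length $r_k$, then the limit is $Z^1$ and $(y_k-x_k)/r_k\to e_n$.
\end{cor}

\begin{proof}
Compactness follows from (\ref{basic}). The rescaled domains converge to $H$, and $h\to h_0$ at the origin. Lemmas \ref{structure}(a) and \ref{rays} therefore give (i) and (ii) in the limit. In the last case the limit equals $1/2$ at the origin, so it is $Z^1$. The only zero of $Z^1$ on the unit sphere is $-e_n$.
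\end{proof}

To \emph{normalize} a ray $[x,y]$ of length $r$ means to replace $z$ by $r^{-2}z(y+r\,\cdot)$, keeping the names of all objects. We need a scale-invariant form of the H\"older estimate in \cite[\S7]{CM} and \cite[\S3]{I1}.

\begin{lem}\label{holder}
There is $\beta\in(0,1)$ such that for any two rays $[x,y]$ and $[\tilde x,\tilde y]$ close to $0$, with $r=|x-y|$ and $|x-\tilde x|\le r/16$,
$$|y-\tilde y|\le Cr\big(|x-\tilde x|/r\big)^\beta.$$
\end{lem}

\begin{proof}
Normalize $[x,y]$. Both rays are almost vertical, so $|\tilde y|\le1/8$. The ball $B_1$ misses $K$, so $c\chi_\Lambda\le M_v\le C\chi_\Lambda$ there. If a convex set $\Sigma\subset B_1$ has its barycenter in $\ov\Lambda$, then $|\Lambda\cap\Sigma|\le2^n|\Lambda\cap\frac12\cdot\Sigma|$ by convexity of $\Lambda$, and so $M_v(\Sigma)\le CM_v(\frac12\cdot\Sigma)$.

There is $t_0>0$ such that, for all rays close enough to the contact point,
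$$\Sigma_t(p)\subset B_{1/4}(p)\qquad\text{for }p\in\ov\Lambda\cap B_{1/2},\ t\le t_0.$$
Indeed, a section violating this contains points $p\pm e$ with $|e|=1/(4n)$, since $p$ is its barycenter. Then $v(p+e)+v(p-e)-2v(p)\le2t$. If there were no such $t_0$, Corollary \ref{blowup} would make $q-Z^1$ affine on a segment centered in $\ov H$, which is false.

Iterating Lemma \ref{decay}, we get $\diam\Sigma_t(p)\le Ct^\beta$ for $p\in\ov\Lambda\cap B_{1/4}$ and $t\le t_0$. Take $p=\tilde y/2$. By convexity,
$$\tfrac12\big(v(0)+v(\tilde y)\big)-v(p)\le\tfrac14(\tilde x-x)\cdot\tilde y\le|\tilde x-x|.$$
So for every $t>|\tilde x-x|$, one of the points $0,\tilde y$ lies in $\Sigma_t(p)$. This gives the estimate when $|\tilde x-x|<t_0$, and otherwise it is trivial.
\end{proof}

\begin{thm}[$C^1$ regularity]\label{cone}
Let $\p\Lambda$ be $C^1$ and let $f,g$ be continuous. Near every $x_0\in\Gamma\cap\p\Lambda$, the free boundary is a $C^1$ hypersurface. It is tangent to $\p\Lambda$ at $x_0$, and $f(x_0)\geq g(x_0)$.
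\end{thm}

\begin{proof}
Let $x_0=0$. The last assertion is $h_0\le1$. Let $x\in\Gamma$ be close to $0$. If $x\notin\p\Lambda$, then $x$ is a limit of points of $U\setminus\ov\Lambda$, and hence is the foot of a ray $[x,y]$. This ray is unique by Lemma \ref{holder}, and we set $N(x):=(y-x)/|y-x|$. If $x\in\p\Lambda$, we set $N(x):=\nu(x)$.

A ray meeting $B_s(x)$ has its foot in $B_{2s}(x)$. As $s\to0$, the directions of these rays converge to $N(x)$. This follows from Lemma \ref{holder} in the first case, and from Corollary \ref{blowup} applied at $x$ in the second. The proof of Theorem \ref{lip} now shows that $\Gamma\cap B_s(x)$ is a graph over $N(x)^\perp$ whose Lipschitz constant tends to zero with $s$. As this holds at every $x$, $\Gamma$ is $C^1$ with inner normal $N$.
\end{proof}

We turn to the transport map. The following lemma is close to the boundary $\varepsilon$-regularity theorems of \cite{CF,MO}. Those assume $C^2$ boundaries or constant densities, so we give a proof in the appendix.

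\begin{lem}\label{epsreg}
For $\beta\in(0,1)$ there are $\eta_0,\beta',C>0$ with the following property. Let $D$ be an open convex set with $B_1\cap\{y_n>\eta_0|y|^{1+\beta}\}\subset D\subset H$. Let $v\geq v(0)=0$ be convex on $\R^n$, with $M_v$ absolutely continuous and $|v-q|\le\eta_0$ on $D\cap B_1$. Assume that

(i) every $x\in\p v(\ov D\cap B_1)$ satisfies $|x|\le2$ and $x_n\geq-\eta_0|x|^{1+\beta}$;

(ii) $\p v(\ov D)\supset B_1\cap\{x_n>\eta_0|x|^{1+\beta}\}$;

(iii) $|M_v-1|\le\eta_0(|y|+|\nabla v|)^\beta$ a.e. in $D\cap B_1$.

\noindent Then $|v-Q|\le C|y|^{2+\beta'}$ on $D\cap B_1$ for a quadratic form $Q$ with $q/2\le Q\le2q$.
\end{lem}

\begin{thm}[Lipschitz regularity of the transport]\label{bilip}
Let $\p\Lambda$ be $C^{1,\alpha}$, let $f,g$ be $C^{0,\alpha}$, and put $G:=\Lambda\setminus K$. Near every contact point, $T$ has a bi-Lipschitz representative on $\spt f_m$. Moreover, near such a point $v$ is $C^2$ in $G$ up to $\p\Lambda\setminus K$, and for some $\beta>0$,
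\begin{equation}\label{elliptic}
cI\le D^2v(y)\le CI,\qquad d^\beta[D^2v]_{C^{0,\beta}(B_{d/2}(y))}\le C\qquad\big(y\in G,\ d=d_{\p G}(y)\big).
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: expansion at the end of a ray.} Let $[x,\bar y]$ be a ray of length $r=d_K(\bar y)$. Normalize it, and rotate so that $\nu(\bar y)=e_n$. Below, $o(1)$ refers to the ray tending to the contact point. Let $A$ be the linear map which fixes $\p H$ pointwise, sends $e_n$ to a positive multiple of $N(x)$, and satisfies $(\det A)^2=f(x)/g(\bar y)$. Then $A=\operatorname{diag}(1,\dots,1,h_0^{-1/2})+o(1)$.

We apply Lemma \ref{epsreg} to $v_x\circ A$ and $D=A^{-1}\Lambda$, with exponent $\min\{\alpha,\beta/2\}$, where $\beta$ is from Lemma \ref{holder}. By Corollary \ref{blowup}, and since $Z^1$ is $C^1$, this function and its subgradients are within $o(1)$ of $q$ and $\nabla q$ on $\ov D\cap B_1$. Also $K$ misses $A(\ov D\cap B_1)$, so (iii) follows from Lemma \ref{structure}(a). By Theorem \ref{cone} and Lemma \ref{holder}, on bounded parts of $\Gamma$,
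$$|N(\tilde x)-N(x)|\le\min\{o(1),C|\tilde x-x|^\beta\}\le o(1)|\tilde x-x|^{\beta/2}.$$
The subgradients of $v_x\circ A$ are the vectors $A^T(\tilde x-x)$ with $\tilde x\in\p v$, and their last component is $Ae_n\cdot(\tilde x-x)$. So (i) and (ii) follow from Lemma \ref{structure}(c). In the original variables, we obtain a quadratic polynomial $Q_{\bar y}$ with $\nabla Q_{\bar y}(\bar y)=x$, $cI\le D^2Q_{\bar y}\le CI$, and
\begin{equation}\label{expansion}
|v-Q_{\bar y}|\le Cr^{-\beta'}|y-\bar y|^{2+\beta'}\qquad\text{on }\Lambda\cap B_{r/2}(\bar y).
\end{equation}

\emph{Step 2: proof of (\ref{elliptic}).} Take any sequence $y_k\in G$ tending to $0$, and let $d_k=d_{\p G}(y_k)$. We claim that, modulo affine functions, a subsequence of $d_k^{-2}v(y_k+d_k\,\cdot)$ converges on $B_1$ to a strictly convex function. We may assume that $d_{\p\Lambda}(y_k)/d_K(y_k)$ has a limit in $[0,\infty]$. If the limit is $0$, use (\ref{expansion}) at the nearest point of $\p\Lambda$. If it is finite and positive, use Corollary \ref{blowup} at that point, and Lemma \ref{gsreg}. If it is infinite, let $x_k\in K\cap\Lambda$ be nearest to $y_k$. By Lemma \ref{growth}, $cq(\cdot-x_k)\le v_{x_k}\le q(\cdot-x_k)$ on $\Lambda$ near $0$. The rescalings then subconverge to an entire convex function of quadratic growth, whose Monge-Amp\`ere measure lies between positive constants. It is strictly convex by Theorem \ref{caff}.

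Theorem \ref{caff} now gives uniform $C^{1,\beta}$ bounds in $B_{3/4}$ along the subsequence. Hence $h$ is uniformly H\"older continuous there, and we get uniform $C^{2,\alpha\beta}$ bounds in $B_{1/2}$. As the sequence was arbitrary and $\det D^2v\geq c$, (\ref{elliptic}) follows.

\emph{Step 3: conclusion.} Let $\bar y\in\p\Lambda\setminus K$ be nearest to $y\in G$, with $d=|y-\bar y|\ll r$. Interpolating between (\ref{expansion}) and (\ref{elliptic}) gives $|D^2v(y)-D^2Q_{\bar y}|\le C(d/r)^{\beta''}$ for some $\beta''>0$. Comparing (\ref{expansion}) at nearby points shows that $Q_{\bar y}$ is continuous in $\bar y$. So $v$ is $C^2$ up to $\p\Lambda\setminus K$.

On the convex set $\Lambda\cap B_\rho$, with $\rho$ small, $\nabla z$ is continuous, vanishes on $K$, and has bounded derivatives off $K$. Thus $\nabla v$ is Lipschitz there. It is bi-Lipschitz because $D^2v\geq cI$ a.e. Finally, $\p u(0)=\{0\}$, so $T(x)\in\Lambda\cap B_\rho$ and $\nabla v(T(x))=x$ for $f_m$-a.e. $x$ near $0$.
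\end{proof}

\section{The modulus of continuity of the normal}\label{S4}

In this section $\p\Lambda$ is $C^{1,\alpha}$, $f$ and $g$ are Lipschitz, $0$ is a contact point, and $a:=1-h_0>0$. We work in a small neighborhood of $0$. On $\p\Lambda$, derivatives are taken from inside $\Lambda$. Define
$$LF:=v^{ij}\p_{ij}F\quad\text{in }G,\qquad\B F:=F-\nabla z\cdot\nabla F\quad\text{on }\p\Lambda\setminus K.$$
By Theorem \ref{bilip}, $L$ is uniformly elliptic and $h$ is Lipschitz. So $z\in W^{3,p}_{loc}(G)$ for all finite $p$, and $L\p_\xi z=-\p_\xi\log h$ is bounded.

At the end of a ray $[x,y]$ we have $\nabla z=y-x$, by (\ref{expansion}). Hence the non-negative function $W:=z-\frac12|\nabla z|^2$ vanishes on $\p\Lambda$. Since $\nabla W=D^2v\,\nabla z$ and $\B\p_\xi z=\p_\xi W$,
\begin{equation}\label{robin}
\B\p_\xi z=\omega\,\xi\cdot\nu,\qquad\text{where }\omega:=|\nabla W|\geq c|\nabla z|.
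\end{equation}
The vector $\nabla z$ points into $\Lambda$, so $\B F<0$ at a negative minimum of $F$ on $\p\Lambda\setminus K$. This gives the following \emph{maximum principle}. If $O$ is a ball, $LF\le0$ and $\B F\geq0$ in $O$, and $F\geq0$ on $\ov G\cap(\p O\cup(K\cap O))$, then $F\geq0$ in $G\cap O$. Here and below, $F$ is continuous on $\ov G$, $W^{2,n}_{loc}$ in $G$, and $C^1$ up to $\p\Lambda\setminus K$.

We have $Lz=\operatorname{tr}(D^2v)^{-1}-n\geq n(h^{-1/n}-1)\geq c$. So for a small $c_1\in(0,\frac12)$, the functions $\Theta_p:=c_1|y-p|^2-z$ satisfy
\begin{equation}\label{theta}
L\Theta_p\le-c_1,\qquad\B\Theta_p=c_1|y-p|^2-2c_1\nabla z\cdot(y-p)+\tfrac12|\nabla z|^2\geq0.
\end{equation}
For $p\in G$ we have $\Theta_p(p)<0$, and the maximum principle gives
\begin{equation}\label{nondeg}
\sup_{\Lambda\cap B_t(p)}z\geq c_1t^2\qquad\text{for small }t.
\end{equation}

A \emph{frame} with center $\bar y\in\p\Lambda\cap\ov G$ and scale $s$ is obtained by moving $\bar y$ to the origin, rotating so that $\nu(\bar y)=e_n$, and replacing $z$ by $s^{-2}z(s\,\cdot)$. We keep the names of all objects. The preceding facts are invariant under this change. In a frame we have $\Lambda\subset H$ and, with $\kappa:=Cs^\alpha$,
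$$|\nu-e_n|\le\kappa,\qquad\operatorname{osc}h\le\kappa,\qquad|L\p_\xi z|\le\kappa|\xi|\qquad\text{in }B_4.$$
The frame is \emph{$\delta$-flat} if $\kappa\le\delta$ and $\|z-\frac a2y_n^2\|_{C^1(\Lambda\cap B_4)}\le\delta$. By Corollary \ref{blowup}, Theorem \ref{liouville} and (\ref{nondeg}), for every $\delta>0$ and every sufficiently small $s_0>0$,
\begin{equation}\label{flat}
\text{all frames with }|\bar y|\le s_0\text{ and }d_K(\bar y)/s_0\le s\le s_0\text{ are $\delta$-flat.}
\end{equation}

\begin{lem}\label{pos}
Work in a frame, and let $0<t\le3$ and $c_2:=c_1/100$.

(a) Let $\mu>0$. Suppose that, in $B_{t+1/4}$, we have $LF\le c_1\mu$, $\B F\geq0$, $F\geq\mu(z-c_1/16)$, and $F\geq0$ on $K$. Then $F\geq0$ in $G\cap B_t$.

(b) Let the frame be $c_2$-flat. Suppose that, in $B_{t+1/4}$, we have $|E|\le c_2$, $|LE|\le c_2$, $|\B E|\le c_2\omega$, and $E=0$ on $K$. Then $|E|\le\p_nz$ in $G\cap B_t$.
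\end{lem}

\begin{proof}
For (a), let $p\in G\cap B_t$ and apply the maximum principle to $F+\mu\Theta_p$ in $B_{1/4}(p)$. For (b), flatness gives $\p_nz\geq z/2-2c_2$ in $G\cap B_4$. By (\ref{robin}), part (a) applies to $F=\p_nz\pm E$ with $\mu=1/2$.
\end{proof}

We will iterate the inequality
\begin{equation}\label{slope}
|\nabla'z|\le\e\,\p_nz\qquad\text{in }G\cap B_1.
\end{equation}
For $\e\le1$ it holds in every $c_2\e$-flat frame, by Lemma \ref{pos}(b) with $E=\p_ez/\e$ and $e\perp e_n$. The next lemma says that a slope of order $\e$ in the interior forces rays of length of order $\e$.

\begin{lem}\label{detach}
For each $\tau\in(0,1)$ there are $t\in(0,\frac18)$ and $\e_1>0$ with the following property. Suppose that (\ref{slope}) holds in a frame, with $\e\le\e_1$ and $\kappa\le\e^3$, and that $\p_1z\geq\tau\e t$ on the segment from $te_n$ to $te_n+e_1/4$. Then
$$|\nabla z|\geq\tau\e/16\qquad\text{on }\p\Lambda\cap B_1\cap\{|y'-e_1/4|\le\tau/32\}.$$
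\end{lem}

\begin{proof}
The function $r:=\sqrt{2z}$ satisfies $|\nabla r|\le1$ and $|\nabla'r|\le\e$ in $G\cap B_1$. On $\p\Lambda\cap B_1$ it equals $|\nabla z|$ and is a $2\e$-Lipschitz function of $y'$. If $r(0)\geq3\e$ we are done, so assume $r\le5\e$ on $\p\Lambda\cap B_1$.

By (\ref{slope}), the part of $G$ in $B_{3/4}$ is the region above an $\e$-Lipschitz graph $y_n=\sigma(y')\geq0$ with $\sigma(0)=0$. Each point of this graph lies in $K$ or in $\p\Lambda$, so $r\le5\e$ on it. With $d:=y_n-\sigma(y')$, we get $|\nabla z|\le r\le d+5\e$ and $|\nabla'z|\le\e(d+5\e)$. By (\ref{elliptic}) and the interior gradient estimate for $L$,
$$|\nabla\nabla'z|\le C\e+C\min\{1,\e^2/d\}\qquad\text{in }G\cap B_{1/2}.$$
Put $\bar a:=1-h(0)>0$, where $0$ is the center of the frame. Expanding $\det(I-D^2z)=h$ gives $|\p_{nn}z-\bar a|\le C|\nabla\nabla'z|+\kappa$. Hence, for $|y'|\le1/4$ and $\e\le\e_1(t)$,
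$$\int_{\sigma(y')}^t|\p_{nn}z-\bar a|\,dy_n\le C\e t+C\e^2|\log\e|\le C\e t.$$
Let $b(y')$ be the value of $\p_nz-\bar ay_n$ at $(y',\sigma(y'))$. At that point $z=O(\e^2)$, while $b,\sigma=O(\e)$. Integrating once more, we find
$$\Big|z(y',t)-\frac{\bar a}2t^2-b(y')t\Big|\le C\e t^2,$$
with $C$ independent of $t$. The hypothesis on $\p_1z$ therefore gives $b(e_1/4)-b(0)\geq\tau\e/4-C\e t$. Fix $t$ so small that $Ct\le\tau/8$. As $b(0)\geq0$, we obtain $\p_nz\geq\tau\e/8$ at the point of the graph above $e_1/4$. This point is not in $K$, so it is in $\p\Lambda$. The Lipschitz bound for $r$ finishes the proof.
\end{proof}

\begin{lem}\label{improve}
There are $\e_0,\delta,c_3>0$ with the following property. If (\ref{slope}) holds in a $\delta$-flat frame, with $\e\le\e_0$ and $\kappa\le\e^3$, then $|\nabla'z|\le(\e-c_3\e^2)\p_nz$ in $G\cap B_{1/4}$.
\end{lem}

\begin{proof}
After a rotation about $e_n$, it suffices to bound $\p_1z$ from above. In $B_1$, the function $F:=\p_nz-\p_1z/\e$ satisfies
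$$F\geq0,\qquad|LF|\le2\e^2,\qquad\B F\geq\omega/2\geq c|\nabla z|.$$
Let $D_t:=\ov{B_{3/4}}\cap\{y_n\geq t\}$. Since $G\supset B_1\cap\{y_n>\e\}$, the Harnack inequality gives
\begin{equation}\label{harnack}
\max_{D_t}F\le C_t\big(\min_{D_t}F+\e^2\big)\qquad\text{when }\e\le t/2.
\end{equation}
We use this for finitely many fixed values of $t$, and choose $\delta$ and $\e_0$ last.

\emph{Claim:} $F(e_n/2)\geq c\e$.

We may assume $F(e_n/2)\le\e$. Take $\tau=a/2$ and the corresponding $t$ from Lemma \ref{detach}. By flatness and (\ref{harnack}),
$$\p_1z=\e(\p_nz-F)\geq\e(at-\delta-2C_t\e)\geq\tau\e t\qquad\text{on }D_t.$$
Let $\varrho=\tau/100$, $p=e_1/4-\varrho e_n$, and $O=B_{3\varrho}(p)$. By Lemma \ref{detach}, $\B F\geq c\e$ on $\p\Lambda\cap O$. Moreover $K$ misses $\ov\Lambda\cap O$, since $\p_nz\geq0$. For a large $M$, the function $\chi:=e^{-M|y-p|^2}-e^{-9M\varrho^2}$ satisfies $L\chi\geq c$ in $G\cap O$ and $|\B\chi|\le C$. The maximum principle gives $F\geq c'\e\chi$ in $G\cap O$ for a small $c'>0$. Evaluating at $e_1/4+\varrho e_n$ and using (\ref{harnack}) proves the claim.

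Now fix $t'$ so that, by flatness, $z\le c_1/32$ in $G\cap B_{1/2}\cap\{y_n\le t'\}$. By the claim and (\ref{harnack}), $F\geq2\mu$ on $D_{t'}$, where $\mu=c''\e$. Since $0\le z,\p_nz\le1$ in $G\cap B_{1/2}$,
$$\tilde F:=F-\frac{c_1\mu}{32}\,\p_nz\geq\mu\Big(z-\frac{c_1}{16}\Big)\qquad\text{in }G\cap B_{1/2}.$$
Also $L\tilde F\le3\e^2\le c_1\mu$, $\B\tilde F\geq0$, and $\tilde F=0$ on $K$. Lemma \ref{pos}(a) gives $\tilde F\geq0$ in $G\cap B_{1/4}$, which is the assertion.
\end{proof}

\begin{thm}[Logarithmic modulus]\label{logthm}
Let $\p\Lambda$ be $C^{1,\alpha}$ and let $f,g$ be Lipschitz. If $x_0\in\Gamma\cap\p\Lambda$ and $f(x_0)\ne g(x_0)$, then
$$|N(x)-N(\tilde x)|\le\frac C{\big|\log|x-\tilde x|\big|}\qquad\text{for all }x,\tilde x\in\Gamma\text{ close to }x_0.$$
\end{thm}

\begin{proof}
Let $x_0=0$. By Theorem \ref{cone}, $a>0$. Starting from $\e_0$, define $\e_{k+1}=\e_k-c_3\e_k^2$. Then $\e_k$ is comparable to $1/(k+1)$. Choose $s_0$ so small that (\ref{flat}) gives flatness $\min\{\delta,c_2\e_0\}$, and that $\kappa\le\e_k^3$ at the scale $s_k:=4^{-k}s_0$ for every $k$.

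Let $[x,y]$ be a ray of length $r$ close to $0$, and use the frames with center $y$ and scales $s_k$. In the first, (\ref{slope}) holds with $\e_0$. By Lemma \ref{improve}, it holds with $\e_k$ in the $k$-th as long as $s_k\geq r/s_0$. The last such $k$ is comparable to $|\log r|$. Since $\nabla z(y)=y-x$,
\begin{equation}\label{angle}
|N(x)-\nu(y)|\le C/|\log r|.
\end{equation}

Now let $x,\tilde x\in\Gamma$ have rays of lengths $r\geq\tilde r$, where a contact point counts as a ray of length zero. Put $l=|x-\tilde x|$. If $r\geq\sqrt l$, Lemma \ref{holder} gives $|N(x)-N(\tilde x)|\le Cl^{\beta/2}$. Otherwise the two ends are within $3\sqrt l$ of each other, and (\ref{angle}) gives the bound $C/|\log l|+Cl^{\alpha/2}$.
\end{proof}

For strictly convex domains, $\Gamma\setminus\p\Lambda$ is a $C^{1,\beta}_{loc}$ hypersurface for some $\beta>0$ \cite[Corollary 3.13]{I1}. Theorems \ref{lip}, \ref{cone} and \ref{logthm} supply the missing points.

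\begin{cor}[The entire free boundary]\label{global}
Let $\Omega$ and $\Lambda$ be strictly convex, with $\p\Lambda$ of class $C^1$. Then $\Gamma$ is locally a Lipschitz graph, and it is a $C^1$ hypersurface if $f,g$ are continuous. If $\p\Lambda$ is $C^{1,\alpha}$, $f,g$ are Lipschitz, and $f\ne g$ on $\Gamma\cap\p\Lambda$, then its normal locally has modulus of continuity $C/|\log r|$.
\end{cor}

\section{Analysis of the contact set}\label{S5}

Whether contact occurs depends on the order of the densities.

\begin{thm}[Absence of contact]\label{nocontact}
Let $\p\Lambda$ be $C^1$, and suppose $f(x)\le g(y)+C|x-y|$ for all $x\in\Omega$ and $y\in\Lambda$. Then $\ov\Gamma\cap\ov\Lambda=\emptyset$.
\end{thm}

\begin{proof}
By Lemma \ref{structure}(a), $\det(I-D^2z)\geq h\geq1-C|\nabla z|$ a.e. in $\Lambda\cap\{z<\lambda\}$. The arithmetic-geometric mean inequality gives $\Delta z\le C|\nabla z|$ a.e. there. Since $z$ is semiconcave, it is a weak supersolution of $\Delta+b\cdot\nabla$ in this set, for some bounded vector field $b$. By the strong maximum principle, $K\cap\Lambda$ is open. It is not all of $\Lambda$, because $\gamma$ is not concentrated on the diagonal. So $z>0$ in $\Lambda$.

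Suppose $0\in K\cap\p\Lambda$ and $\nu(0)=e_n$. For small $\eta,\varrho>0$, the function $\chi:=|y|^{-\eta}(y_n^2-|y'|^2/n)$ is a subsolution in $O:=B_\varrho\cap\{\sqrt n\,y_n>|y'|\}$. Indeed, $\Delta\chi\geq|y|^{-\eta}/n$ and $|\nabla\chi|\le C|y|^{1-\eta}$. As $\ov O\setminus\{0\}\subset\Lambda$, the maximum principle gives $z\geq c\chi$ in $O$. This contradicts $z\le q$. Thus $K\cap\ov\Lambda=\emptyset$, and $\ov\Gamma\subset K$.
\end{proof}

\begin{thm}[Occurrence of contact]\label{contact}
Suppose $\sup_\Lambda g<\inf_\Omega f$. Every compact subset of $\Omega\cap\p\Lambda$ is contained in $\Gamma$ once $m$ is close enough to $m_0$.
\end{thm}

\begin{proof}
We may assume $\Omega\cap\Lambda\ne\emptyset$. Since $m_0<\|g\|_{L^1}$, there is a point $p\in\p\Omega\cap\Lambda$. Both $(f-g)_+$ and $(g-f)_+$ have positive mass in each ball $B_\varrho(p)$. By Lemma \ref{structure}(a), $f_m$ and $g_m$ exceed $\min\{f,g\}$ by non-negative functions of mass $m-m_0$. So if $m-m_0$ is small, both $\{f_m<f\}$ and $\{g_m<g\}$ have positive measure in $B_\varrho(p)$, and (\ref{dual}) gives $\lambda\le2\varrho^2$. Hence $\lambda\to0$ as $m\downarrow m_0$.

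Define $c\in(0,1)$ by $(1-c)^n=\sup g/\inf f$. Suppose $B_\varrho(x)\subset\Omega$ and $\lambda\le c\varrho^2/2$. In $B_\varrho(x)\setminus K$, the convex function $q-cq(\cdot-x)$ has Monge-Amp\`ere measure at least $M_v$. It lies below $v$ on the boundary of this set, because $z\le\lambda$ on $\ov\Omega$. Lemma \ref{comp}(a) gives $z(x)=0$. Thus $K$ contains any given compact subset of $\Omega$ when $m$ is close to $m_0$. We conclude by Lemma \ref{structure}(c).
\end{proof}

We can now show that Theorem \ref{logthm} is optimal in every dimension.

\begin{thm}[Sharpness]\label{sharp}
Let $\Omega$ and $\Lambda$ be unit balls whose centers are at distance $3/2$, with $f=2$ and $g=1$ on them. If $m>m_0$ is close to $m_0$, then $\Gamma\cap\p\Lambda$ is a closed spherical cap. For every $x_0$ on its rim and all small $s$,
$$\frac{c\,s}{|\log s|}\le\sup_{\Gamma\cap B_s(x_0)}d_\Lambda\le\frac{C\,s}{|\log s|}.$$
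In particular, the normal of $\Gamma$ is neither H\"older nor Dini continuous at $x_0$.
\end{thm}

\begin{proof}
\emph{Step 1: symmetry.} In this step $\Lambda=B_1(0)$ and $\Omega=B_1(p)$. We use polarization; see \cite{BS}. Let $\Pi$ be a closed half-space with $0\in\p\Pi$ and $p\in\Pi$, and let $y\mapsto y^*$ be the reflection in $\p\Pi$. For a function $F$, let $F^\sharp(y)$ be the smaller of $F(y),F(y^*)$ if $y\in\Pi$, and the larger otherwise.

We have $\psi(y)-w(x)\le q(x-y)$ on $\R^n\times\ov\Lambda$, and the same holds for $\psi^\sharp,w^\sharp$. Indeed, reflecting both points preserves $|x-y|$, and if $x,y$ lie on opposite sides, reflecting one of them does not increase it. Since $w^\sharp\geq0$ and $\psi^\sharp\le\lambda$,
\begin{equation}\label{polar}
\int g\psi^\sharp-\int fw^\sharp\le\int q(x-y)\,d\gamma+\lambda\int(g-g_m)=\int g\psi-\int fw.
\end{equation}
On the other hand, $\int g\psi^\sharp=\int g\psi$. Also $\int fw^\sharp\le\int fw$, because $x\in\Pi$ and $x^*\in\Omega$ imply $x\in\Omega$. So (\ref{polar}) is an equality, and $(w^\sharp,\psi^\sharp)$ satisfies (\ref{dual}). Hence $\nabla\psi^\sharp(y)=y-x=\nabla\psi(y)$ for $\gamma$-a.e. $(x,y)$, and both gradients vanish a.e. on $\{g_m<g\}$. The two Lipschitz functions have the same integral, so $\psi^\sharp=\psi$.

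As $\Pi$ was arbitrary, $\psi=\min\{z,\lambda\}$ depends only on $|y|$ and the angle $\vartheta$ between $y$ and $p$, and is nondecreasing in $\vartheta$. Thus $K\cap\p\Lambda$ is a closed cap in $\ov\Omega$. It has positive radius by Theorem \ref{contact}. Suppose it contained a point $x\in\p\Omega$. Then $(x-p)\cdot x=-1/8$, so the outer normal half-line of $\Omega$ at $x$ enters $\Lambda$. On this half-line $z\geq\frac12d_\Omega^2=q(\cdot-x)$, that is, $v_x=0$. This contradicts Lemma \ref{growth}. So the cap lies in $\Omega$ and is the contact set. The upper bound now follows from Theorem \ref{logthm}.

\emph{Step 2: a positive solution.} Take coordinates with $x_0=0$, $\Lambda=B_1(e_n)$, and $e_1$ the direction of increasing $\vartheta$. Note that $0\in\ov G$. Let
$$\zeta:=(1-y_n)\p_1z+y_1\p_nz$$
be the derivative of $z$ along a rotation of $\Lambda$. The equation $\det(I-D^2z)=1/2$ and the condition $W=0$ on $\p\Lambda$ are invariant under these rotations. So $L\zeta=0$ and $\B\zeta=0$ near $0$. By Step 1, near $0$,
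\begin{equation}\label{zeta}
\zeta\geq0,\qquad|\nabla'z|\le2\zeta+C|y||\nabla z|,\qquad|\p_1z-\zeta|\le C|y||\nabla z|.
\end{equation}
By (\ref{slope}), near $0$ we have $|\nabla z|\le2\p_nz$, and $G$ is the region above a Lipschitz graph. Since $z$ is not constant on $\p\Lambda$ near $0$, the strong maximum principle gives $\zeta>0$ in $G$ near $0$.

Use the frames with center $0$ and scales $2^{-k}$, for large $k$. By (\ref{flat}) they become arbitrarily flat. Set
$$\zeta_k(y):=2^k\zeta(2^{-k}y),\qquad\e_k:=\zeta_k(e_n/2),\qquad E_k:=\sup_{G\cap B_1}\zeta_k.$$
Then $0<\e_k\le E_k\to0$. By the Harnack inequality, $C_1^{-1}\le\e_k/\e_{k+1}\le C_1$. Lemma \ref{pos}(b) gives $\zeta_k\le CE_k\p_nz$ in $G\cap B_{3/4}$. Using this in $\{y_n\le t\}$ and the Harnack inequality in $\{y_n\geq t\}$, we get, for fixed small $t$ and large $k$,
$$E_{k+1}\le\max\{CtE_k,\,C_t\e_{k+1}\}.$$
Choosing $Ct\le1/C_1$ shows that $E_k/\e_k$ is bounded. By (\ref{zeta}), inequality (\ref{slope}) therefore holds in the $k$-th frame with
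$$\bar\e_k:=C(\e_k+2^{-k})$$
in place of $\e$. In particular $B_1\cap\{y_n>\bar\e_k\}\subset G\subset H$. The Harnack inequality and Hopf's lemma, applied in the preceding frame, give
\begin{equation}\label{hopf}
\zeta_k\geq c\,\e_k(y_n-\bar\e_k)\qquad\text{in }G\cap B_1,
\end{equation}
after enlarging the constant in $\bar\e_k$.

\emph{Step 3: $\e_k\geq c/k$.} Fix $M$ so large that $P:=|y|^2+M(y_n-y_n^2)$ satisfies $LP\le0$. Suppose $\zeta_k\geq\mu(y_n-\eta)$ in $G\cap B_1$, with $0<M\eta\le1/3$. Then $\zeta_k\geq\mu(y_n-\bar\e_k-\eta P)$ on $\p(G\cap B_1)$, and hence inside. Since $P\le1/4+My_n$ in $B_{1/2}$, it follows that in the next frame
$$\zeta_{k+1}\geq\mu'(y_n-\eta')\ \text{ in }G\cap B_1,\qquad\mu'=(1-M\eta)\mu,\quad\eta'=3\bar\e_k+\tfrac34\eta.$$
Start this recursion from (\ref{hopf}) at an index $i\geq k_0$, with $k_0$ large. The successive values $\eta_k$ remain small, and $\sum_{k=i}^{j-1}\eta_k\le16\sum_{k=i}^{j-1}\bar\e_k$. Evaluating at $e_n/2$, we find $c_4\in(0,1)$ such that
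\begin{equation}\label{loss}
\e_j\geq c_4\,\e_i\exp\Big(-C\sum_{k=i}^{j-1}\e_k\Big)\qquad\text{for }j>i\geq k_0.
\end{equation}
For large $j$, let $i$ be the last index in $[k_0,j)$ with $\e_i\geq2\e_j/c_4$. It exists because $\e_j\to0$. Then $\e_k\le C\e_j$ for $i\le k<j$, and (\ref{loss}) gives $\log2\le Cj\e_j$.

\emph{Step 4: conclusion.} For large $k$ we now have $c/k\le\bar\e_k\le C\e_k$ and $\kappa\le\bar\e_k^{\,3}$. By (\ref{zeta}) and (\ref{hopf}), there is $\tau>0$ such that, for each fixed $t>0$ and all large $k$, $\p_1z\geq\tau\bar\e_kt$ on $B_1\cap\{y_n=t\}$. By Lemma \ref{detach}, the point of $\p\Lambda$ above $e_1/4$ is the end of a ray of length at least $c/k$. Its foot lies in $\Gamma\cap B_1$ and, by (\ref{oblique}), has distance at least $c/k$ from $\Lambda$. Scaling back gives the lower bound. Since $\Gamma$ is tangent to the sphere $\p\Lambda$ at $x_0$, the oscillation of $N$ on $\Gamma\cap B_s(x_0)$ is at least $c/|\log s|$.
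\end{proof}

\section{Open problems}\label{S6}

\noindent 1. At a contact point with $f=g$, Theorems \ref{cone} and \ref{bilip} apply, but we have not proved a rate for the normal. The nondegeneracy (\ref{nondeg}) is lost there. Does the logarithmic modulus still hold?

\medskip
\noindent 2. Apart from Theorem \ref{nocontact}, our results concern points of $\Omega$. When $f>g$, the closure of $\Gamma$ might reach $\p\Omega\cap\p\Lambda$. Step 1 of the proof of Theorem \ref{sharp} excludes this when the outer normals make an obtuse angle. The other angles lead to a different blow-up problem.

\medskip
\noindent 3. In Theorem \ref{sharp} the free boundary leaves $\p\Lambda$ along an $(n-2)$-sphere. For smooth data with $f>g$, does the relative boundary of the contact set always have dimension at most $n-2$?

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{epsreg}]
We use reflection and iteration, as in \cite{C4,CF}. Put $\beta'=\beta/(2n)$. We choose $\theta$, then $\eta$, then $\eta_0$ small, and set $\mu_k:=\eta\theta^{k\beta'}$. We construct matrices $A_k$ of determinant one, preserving $\p H$ and the positive $y_n$-axis, with $A_0=I$ and $|A_{k+1}-A_k|\le C\mu_k$, such that
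\begin{equation}\label{ind}
|v_k-q|\le\mu_k\ \text{ on }D_k\cap B_1,\qquad v_k:=\theta^{-2k}v(\theta^kA_k\,\cdot),\quad D_k:=\theta^{-k}A_k^{-1}D.
\end{equation}
The lemma then follows with $Q=q(A^{-1}\cdot)$, where $A=\lim A_k$.

Suppose that (\ref{ind}) holds for $k$. Note that $A_k$ is close to $I$. Let $x\in\p v_k(y)$ with $y\in\ov{D_k}\cap B_{1/2}$. For unit vectors $e$ with $e\cdot e_n\geq1/2$ we have $y+e/4\in D_k$, so $x\cdot e\le4$. By (i), $x_n\geq-C\eta_0|x|$. Together these give $|x|\le C$. Hence, with $\delta:=C\eta_0\theta^{k\beta}$,
$$\p_nv_k\geq-\delta,\qquad|M_{v_k}-1|\le\delta\qquad\text{a.e. in }D_k\cap B_{1/2}.$$
Moreover, both $D_k$ and $\p v_k(\ov{D_k})$ contain $B_1\cap\{y_n\geq\delta\}$, and $M_{v_k}\le2$ in $D_k\cap B_1$. The function
$$\hat v(y):=v_k(y',|y_n|+\delta)+\delta|y_n|$$
is therefore convex in $B_{1/3}$, with $|\hat v-q|\le2\mu_k$, and $|M_{\hat v}-1|\le\delta$ off $\p H$.

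We next bound the mass on $\p H$. Let $\hat x\in\p\hat v(y',0)$ with $|y'|<1/4$ and $\hat x_n\geq2\delta$, and put $x=\hat x-\delta e_n$. Since $\hat v$ is close to $q$, we have $|x|\le1/3$. So $x\in\p v_k(\tilde y)$ for some $\tilde y\in\ov{D_k}$. Here $|\tilde y|<1$, since otherwise convexity would give $|x|\geq v_k(\tilde y/|\tilde y|)\geq1/2-\eta$. The function $v_k-x\cdot y$ is minimized over $\R^n$ at $\tilde y$, and over $\{y_n\geq\delta\}$ at $(y',\delta)$. Thus either $\tilde y_n<\delta$ or $x\in\p v_k(y',\delta)$. In both cases $x$ lies in $\p v_k(\ov{D_k}\cap B_1\cap\{y_n\le\delta\})$, a set of measure at most $C\delta$. By the symmetry of $\hat v$, we conclude that $|M_{\hat v}-1|(B_{1/4})\le C\delta$.

The convex set $O:=\{\hat v<1/50\}$ lies between $B_{1/6}$ and $B_{1/4}$. Let $\bar v$ solve $M_{\bar v}=1$ in $O$ with $\bar v=1/50$ on $\p O$. It is even in $y_n$, and $|\bar v-\hat v|\le C\delta^{1/n}\le\mu_k$ by Lemma \ref{comp}(c). By Theorem \ref{caff} and Schauder theory, $\bar v$ is smooth with universal bounds in $B_{1/7}$. So $\bar v-q$ solves a uniformly elliptic linear equation with smooth coefficients there, and
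$$\|\bar v-q\|_{C^3(B_{1/8})}\le C\mu_k.$$
Since $\hat v\geq0$ and $\hat v(0)\le C\delta$, we also have $|\bar v(0)|+|\nabla\bar v(0)|^2\le C\delta^{1/n}$.

Set $A_{k+1}:=A_k\big(D^2\bar v(0)\big)^{-1/2}$, which has the required properties. As $|v_k-\hat v|\le C\delta$ on $D_k\cap B_{1/4}$, Taylor's formula gives
$$|v_{k+1}-q|\le C\theta\mu_k+C\theta^{-2}\delta^{1/(2n)}\qquad\text{on }D_{k+1}\cap B_1.$$
The first term is at most $\mu_{k+1}/2$ by the choice of $\theta$, and the second by the choice of $\eta_0$. This proves (\ref{ind}) for $k+1$.
\end{proof}

\end{document}
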